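\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\hdc}{\HH^2_\CC}
\newcommand{\R}{\mathscr R}
\newcommand{\V}{\mathscr V}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Branched covers of complex hyperbolic surfaces\\
along totally real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
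Given an integer $d\geq 2$, we construct a closed complex hyperbolic
surface which has a $d$-fold cyclic cover branched along a totally
real totally geodesic surface. Negatively curved locally symmetric
manifolds have three kinds of totally geodesic submanifolds of
codimension two, and branched covers were known to exist for the two
other kinds. We prove that every cyclic branched cover of the third
kind carries a Riemannian metric with negative definite curvature
operator, whatever the normal injectivity radius of the branch locus.
We thus obtain infinitely many commensurability classes of closed
negatively curved $4$-manifolds with nonzero signature whose
fundamental groups are not virtually K\"ahler.
\end{abstract}

\section{Introduction}

Let $X$ be a closed locally symmetric manifold with negative
curvature, and let $F$ be a closed embedded totally geodesic
submanifold of $X$ with real codimension $2$. The pair $(X,F)$ is then
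modelled on one of
$$
(\HH^n_\RR,\HH^{n-2}_\RR),\qquad (\HH^n_\CC,\HH^{n-1}_\CC),\qquad
(\hdc,\HH^2_\RR)\,,
$$
see for instance \cite[\S 1]{Min}. A cover of $X$ branched along $F$
inherits a singular metric with negative curvature \cite{Gro}. This is
one of the few known sources of closed negatively curved manifolds,
and the main difficulty is to prove that such covers exist.

For the first model, they were constructed by Gromov-Thurston
\cite{GT}. For the second one, after work in low dimension of
Mostow-Siu \cite{MS}, Hirzebruch \cite{Hi2}, Zheng \cite{Zhe} and
Deraux \cite{De1}, they were constructed in all dimensions by
Stover-Toledo \cite{ST}, who thereby answered a question of Gromov.
For the third one, Minemyer \cite{Min} built complete negatively
curved metrics on $X-F$, but to our knowledge no branched cover was
known. In this paper, we solve the existence problem for this last
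model, in every degree.

Let $X$ be a {\it closed complex hyperbolic surface}, that is, the
quotient of $\hdc$ by a torsion-free uniform lattice of $\PU(1,2)$. An
{\it $\RR$-surface} in $X$ is a nonempty closed oriented embedded
surface $F$, possibly disconnected, which is totally real and totally
geodesic. A {\it $d$-fold cyclic cover of $X$ branched along $F$} is a
closed $4$-manifold $M$ with an action of $\ZZ/d\ZZ$ and a quotient
map $p:M\to X$, which is a covering over $X-F$ and has the form
$(z,w)\mapsto(z,w^d)$ in suitable smooth charts along $F=\{w=0\}$.

Such a cover exists as soon as the class $[F]$ is divisible by $d$.
Neither of the known ways of ensuring this applies to $\RR$-surfaces.
The branch loci of \cite{GT} are null-homologous, whereas
$F\cdot F=-\chi(F)>0$. In complex dimension $2$, the automorphic
argument of \cite{ST} treats the classes spanned by totally geodesic
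complex curves, whereas $[F]$ is orthogonal to the K\"ahler class and
has positive square, hence is not of type $(1,1)$. In Section
\ref{sect:surface}, we prove the following result by an explicit
construction.

\begin{theo}\label{theo:existence}
The Deligne-Mostow lattice with weights
$(\frac38,\frac38,\frac38,\frac38,\frac48)$ has a torsion-free
subgroup $\Gamma'$ of finite index such that
$X=\Gamma'\backslash\hdc$ contains an $\RR$-surface $F$ whose
Poincar\'e dual is a sum of cup products of elements of $H^1(X;\ZZ)$.
For every $d\geq 2$, the finite cover $X_d$ of $X$ with group
$H_1(X;\ZZ/d\ZZ)$ has a $d$-fold cyclic cover $M_d$ branched along the
preimage of $F$.
\end{theo}

The passage from cup products to branched covers is the idea of
Stover-Toledo \cite[\S 2]{ST}. The new ingredient is the surface $F$,
which is the preimage of an explicit surface of genus $3$ in the
product of two Fermat quartics.

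The {\it curvature operator} of a Riemannian metric $g$ is the
symmetric bilinear form $\R_g$ on bivectors defined by the curvature
tensor, with the sign for which $\R_g(x\wedge y,x\wedge y)$ is the
sectional curvature when $(x,y)$ is orthonormal. If it is negative
definite, then $g$ is negatively curved. In Sections \ref{sect:cone}
and \ref{sect:smooth}, we prove the following result.

\begin{theo}\label{theo:curvature}
Let $F$ be any $\RR$-surface in any closed complex hyperbolic surface
$X$, and let $d\geq 2$. Every $d$-fold cyclic cover of $X$ branched
along $F$ carries a smooth Riemannian metric with negative definite
curvature operator.
\end{theo}

This is specific to totally real branch loci. By a theorem of Sampson
\cite{Sam}, no closed K\"ahler surface carries such a metric, and this
excludes $X$ itself as well as its cyclic covers branched along
complex curves. The curvature operator of $\hdc$ has a kernel of
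dimension $2$, and we remove it by a global perturbation of the
metric. We obtain this perturbation from the Hahn-Banach theorem, in
the manner of Sullivan \cite{Sul} and Harvey-Lawson \cite{HL}, and
from a vanishing result for sections that are nearly holomorphic in
the sense of Shimura \cite{Shi}.

The two theorems have the following consequence. We say that two
groups are {\it commensurable} if some finite index subgroup of the
first is isomorphic to a finite index subgroup of the second. A {\it
K\"ahler group} is the fundamental group of a compact K\"ahler
manifold, of any dimension.

\begin{coro}\label{coro:intro}
For every $d\geq 2$, the closed negatively curved $4$-manifold $M_d$
satisfies
$$
\frac{\sign(M_d)}{\chi(M_d)}=\frac{35\,d^2+1}{3d\,(37\,d-1)}\;.
$$
The groups $\pi_1(M_d)$ are pairwise noncommensurable. None of them is
commensurable with a K\"ahler group, or with the fundamental group of
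a closed real hyperbolic or Gromov-Thurston $4$-manifold.
\end{coro}

The surfaces $X_d$ all lie in one commensurability class, and the
normal injectivity radius of the branch locus does not depend on
$d$. We do not know whether this radius can be made arbitrarily large.

\section{The complex hyperbolic plane around an $\RR$-plane}
\label{sect:prelim}

We identify $\hdc$ with the unit ball of $\CC^2$, and we denote by $J$
its complex structure. Its metric $g_0$ is normalised to have
sectional curvature in $[-4,-1]$. Up to a constant factor, it has the
K\"ahler potential $\psi(z)=-\log(1-|z|^2)$.

An {\it $\RR$-plane} is the image under an element of $\PU(1,2)$ of
the fixed point set $P_0=\hdc\cap\RR^2$ of $\sigma_0:z\mapsto\ov z$.
The $\RR$-planes are the totally real totally geodesic planes, they
have curvature $-1$, and they are exactly the fixed point sets of the
anti-holomorphic involutions of $\hdc$. We refer to \cite{Gol} and
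\cite[\S 3]{PP} for this correspondence.

Let $F$ be an $\RR$-surface in a closed complex hyperbolic surface
$X$. Its preimage $\wt F$ in $\hdc$ is a locally finite disjoint union
of $\RR$-planes. The map $J$ is an orientation-reversing isomorphism
from the tangent bundle of $F$ to its normal bundle, so that
\begin{equation}\label{eq:selfint}
F\cdot F=-\chi(F)\;.
\end{equation}
For $r_0>0$ small enough, the map $(r,e)\mapsto\exp(rJe)$ identifies
$]0,r_0[\,\times T^1F$ with a punctured tubular neighbourhood of $F$.
Let $\alpha_1,\alpha_2$ be the tautological $1$-forms on $T^1F$, and
let $\alpha_3$ be the connection form. They satisfy
$$
d\alpha_1=-\alpha_2\wedge\alpha_3,\qquad
d\alpha_2=-\alpha_3\wedge\alpha_1,\qquad
d\alpha_3=\alpha_1\wedge\alpha_2\;.
$$
The Jacobi equation along the geodesics normal to $F$ gives
$$
g_0=dr^2+\cosh^2(2r)\,\alpha_1^2+\cosh^2(r)\,\alpha_2^2
+\sinh^2(r)\,\alpha_3^2\;.
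$$

More generally, given positive functions $a_1,a_2,a_3$ of a real
variable $t$, consider the metric
\begin{equation}\label{eq:warped}
g=dt^2+a_1^2\,\alpha_1^2+a_2^2\,\alpha_2^2+a_3^2\,\alpha_3^2\;.
\end{equation}
Let $(e_0,\dots,e_3)$ be the frame dual to $e^0=dt$,
$e^i=a_i\alpha_i$. Let $h_i=a_i'/a_i$ and
$$
\mu_1=\frac{a_1^2-a_2^2+a_3^2}{2a_1a_2a_3},\quad
\mu_2=\frac{a_2^2-a_1^2+a_3^2}{2a_1a_2a_3},\quad
\mu_3=-\,\frac{a_1^2+a_2^2+a_3^2}{2a_1a_2a_3}\;.
$$
The curvature of such metrics is computed in \cite{Min}, with another
normalisation. We give a short proof in the form that we need.

\begin{lemm}\label{lem:blocks}
The form $\R_g$ is the direct sum of three blocks $B_1,B_2,B_3$. For
every cyclic permutation $(i,j,k)$ of $(1,2,3)$, in the basis
$(e_0\wedge e_i,\,e_j\wedge e_k)$, we have
$$
B_i=\begin{pmatrix} -a_i''/a_i & m_i\\
m_i & \mu_i(\mu_j+\mu_k)-\mu_j\mu_k-h_jh_k\end{pmatrix},
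$$
where $m_i=\mu_j(h_k-h_i)+\mu_k(h_j-h_i)$.
\end{lemm}

\begin{proof}
We have $de^i=h_i\,e^0\wedge e^i+(\mu_j+\mu_k)\,e^j\wedge e^k$. Hence
the connection forms, defined by $de^a=-\sum_b\omega^a_b\wedge e^b$,
are $\omega^i_0=h_ie^i$ and $\omega^j_k=\mu_ie^i$. The curvature forms
$\Omega=d\omega+\omega\wedge\omega$ are therefore
\begin{align*}
\Omega^0_i&=-\frac{a_i''}{a_i}\,e^0\wedge e^i+m_i\,e^j\wedge e^k\,,\\
\Omega^j_k&=(\mu_i'+h_i\mu_i)\,e^0\wedge e^i+
\big(\mu_i(\mu_j+\mu_k)-\mu_j\mu_k-h_jh_k\big)\,e^j\wedge e^k\,.
\end{align*}
The symmetry of $\R_g$ gives $\mu_i'+h_i\mu_i=m_i$.
\end{proof}

For $g=g_0$, we have
\begin{equation}\label{eq:model}
h_1=2\mu_1=2\tanh 2r,\qquad h_2=-\mu_2=\tanh r,\qquad
h_3=-\mu_3=\coth r\,.
\end{equation}
Thus $h_2h_3=1$ and $\mu_1(h_2+h_3)=2$, and Lemma \ref{lem:blocks}
gives
$$
B_1=\begin{pmatrix}-4&2\\2&-4\end{pmatrix},\qquad
B_2=B_3=\begin{pmatrix}-1&-1\\-1&-1\end{pmatrix}.
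$$
Hence $\R_{g_0}$ is nonpositive, and its kernel $N$ is spanned by
$$
\xi_2=e_0\wedge e_2-e_3\wedge e_1\qquad{\rm and}\qquad
\xi_3=e_0\wedge e_3-e_1\wedge e_2\;.
$$
Since $g_0$ is K\"ahler, $N$ is the parallel subbundle of
$\Lambda^2TX$ whose complexification is
$\Lambda^2T^{1,0}\oplus\Lambda^2T^{0,1}$.

Given a direct orthonormal frame $(e_1,e_2)$ of $F$, let
$Z_j=\frac{1}{\sqrt2}(e_j-iJe_j)$. The unit section
$\zeta=Z_1\wedge Z_2$ of $\Lambda^2T^{1,0}$ along $F$ does not depend
on this frame. In the limit $r\to0$, we have $e_0=Je_1$ and
$e_3=Je_2$. Hence $\xi_2$ and $\xi_3$ extend continuously to $F$,
where
\begin{equation}\label{eq:zeta}
\zeta=-\tfrac12\,(\xi_3+i\,\xi_2)\;.
\end{equation}

\section{An $\RR$-surface from the Fermat quartic}
\label{sect:surface}

Let $[x:x':w]$ be homogeneous coordinates on $\PP_2(\CC)$. The six
lines
$$
x=0,\quad x=w,\quad x'=0,\quad x'=w,\quad w=0,\quad x+x'=w
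$$
join in pairs the four points $[0:1:1]$, $[1:0:1]$, $[0:1:0]$ and
$[1:0:0]$. Let $S$ be the blow-up of $\PP_2(\CC)$ at these points. We
give the weight $4$ to the strict transforms of the six lines, and the
weight $8$ to the four exceptional curves. These ten curves form a
divisor $D$ with normal crossings, and their weights define an
orbifold structure on $S$.

The surface $S$ is the space of stable configurations of five points
on $\PP_1(\CC)$ with masses
$(\frac38,\frac38,\frac38,\frac38,\frac48)$. The ten curves are the
loci where two points collide, and their weights are
$4=(1-\frac38-\frac38)^{-1}$ and $8=(1-\frac38-\frac48)^{-1}$. We use
the following case of the Deligne-Mostow theorem.

\begin{theo}[\cite{DM}, see also \cite{BHH}]\label{theo:DM}
The orbifold $S$ is isomorphic to $\Gamma\backslash\hdc$, where
$\Gamma$ is a uniform lattice of $\PU(1,2)$.
\end{theo}

We denote by $\varpi:\hdc\to S$ the quotient map, which is the
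universal cover of the orbifold $S$. From now on, we set $w=1$. The
functions $x$ and $x'$ are the projections from two of the four
blown-up points. Hence they define holomorphic maps $S\to\PP_1(\CC)$,
whose fibres over $0$, $1$, $\infty$ are contained in $D$. The set
$$
U=\{(x,x')\in\CC^2\;:\;x+x'\neq 1\}
$$
is an open subset of $S$, and is its own preimage under
$(x,x'):S\to\PP_1(\CC)^2$. It meets $D$ along the four lines
$x,x'\in\{0,1\}$, which have weight $4$.

The anti-holomorphic involution
$[x:x':w]\mapsto[\,\ov x:\ov{x'}:\ov x+\ov{x'}-\ov w\,]$ permutes the
six lines. Hence it induces an automorphism $\sigma$ of the orbifold
$S$, which is given on $U$ by
\begin{equation}\label{eq:sigma}
\sigma(x,x')=\frac{(\,\ov x,\ov{x'}\,)}{\ov x+\ov{x'}-1}\;.
\end{equation}

Let $Q$ be the projective Fermat quartic, with affine equation
$u^4+v^4=1$. We use the coordinates $(u,v,u',v')$ on $Q\times Q$. Let
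$\wh U$ be the preimage of $U$ under the map
$(u^4,{u'}^4):Q\times Q\to\PP_1(\CC)^2$, which has degree $256$. The
two components of the map $\Phi$ below are lifts of forgetful maps,
see \cite{De2}, and compare with the Kummer covers of \cite{Hi2}.

\begin{lemm}\label{lem:Phi}
There exist a torsion-free subgroup $\Gamma'$ of finite index in
$\Gamma$ and a holomorphic map
$\Phi:X=\Gamma'\backslash\hdc\to Q\times Q$ which lifts
$(x,x'):S\to\PP_1(\CC)^2$ and is a finite unramified covering over
$\wh U$.
\end{lemm}

\begin{proof}
All the weights are multiples of $4$. Hence the meromorphic functions
$x\circ\varpi$, $1-x\circ\varpi$, $x'\circ\varpi$, $1-x'\circ\varpi$
have divisors divisible by $4$. Since $\hdc$ is simply connected, they
have meromorphic fourth roots $u,v,u',v'$. The map
$[u:v:1]:\hdc\to Q$ is holomorphic: near a pole of $x\circ\varpi$, it
equals $[1:v/u:1/u]$, and $v/u$ and $1/u$ have holomorphic fourth
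powers there. The same holds for $[u':v':1]$. The group $\Gamma$
multiplies $u,v,u',v'$ by fourth roots of unity. By Selberg's lemma,
it has a torsion-free subgroup $\Gamma'$ of finite index which fixes
these four functions. This defines $\Phi$.

Near a point of $\hdc$ above $(x_0,x'_0)\in U$, there are holomorphic
coordinates $(w_1,w_2)$ with $x\circ\varpi-x_0=w_1^{n_1}$ and
$x'\circ\varpi-x_0'=w_2^{n_2}$. Here $n_1=4$ if $x_0\in\{0,1\}$ and
$n_1=1$ otherwise, and similarly for $n_2$. The map $(u^4,{u'}^4)$ has
the same local form. Hence $\Phi$ is a local biholomorphism over
$\wh U$. Since it is proper, the result follows.
\end{proof}

We now define the surface on which the construction rests. Let
$$
\Sigma=\big\{(y,y',\theta)\in\RR^2\times\,]-\pi,\pi[\;\;:\;
y^4+{y'}^4=2\cos\theta\big\}\;.
$$
This is a nonsingular real-analytic surface contained in
$\{|\theta|\leq\frac\pi2\}$. It bounds a compact convex body, hence is
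a sphere. Let
$$
\wh\Sigma=\big\{(y,y',\theta,v)\in\Sigma\times\CC\;:\;
v^4=1-e^{i\theta}y^4\big\}\;,
$$
and let $j:\wh\Sigma\to\CC^4$ be the map
$$
j(y,y',\theta,v)=(u,v,u',v')=
\big(e^{i\theta/4}\,y,\;\;v,\;\;e^{i\theta/4}\,y',\;\;
e^{i(2\theta+\pi)/4}\,\ov v\,\big)\;.
$$

\begin{prop}\label{prop:genus3}
The set $\wh\Sigma$ is a closed orientable real-analytic surface of
genus $3$, and $j$ is an embedding of $\wh\Sigma$ into $\wh U$. The
image in $U$ of $\wh F=j(\wh\Sigma)$ is fixed pointwise by $\sigma$.
\end{prop}

\begin{proof}
The function $G=1-e^{i\theta}y^4$ on $\Sigma$ vanishes exactly at the
four points $(\pm1,\pm1,0)$. At these points, $(y,\theta)$ are local
coordinates, and $dG=-4y^3dy-i\,d\theta$ is invertible. Hence $0$ is a
regular value of the function $v^4-G$ on the oriented manifold
$\Sigma\times\CC$. Thus $\wh\Sigma$ is a closed orientable
real-analytic surface. It is a $4$-fold cover of $\Sigma$ totally
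ramified over four points. Therefore it is connected, with Euler
characteristic $4\cdot2-4\cdot3=-4$.

On $\wh F$, we clearly have $u^4+v^4=1$. We also have
$$
{u'}^4+{v'}^4=e^{i\theta}{y'}^4-e^{2i\theta}(1-e^{-i\theta}y^4)
=2e^{i\theta}\cos\theta-e^{2i\theta}=1\;.
$$
With $(x,x')=(u^4,{u'}^4)=e^{i\theta}(y^4,{y'}^4)$, we have
\begin{equation}\label{eq:theta}
x+x'-1=e^{2i\theta}\;.
\end{equation}
Hence $\wh F\subset\wh U$, and $\sigma(x,x')=(x,x')$ by Equation
\eqref{eq:sigma}.

By Equation \eqref{eq:theta}, the variable $\theta$ is locally a
smooth function of $(u,v,u',v')$, and then so are $y$, $y'$ and $v$.
Hence $j$ is an immersion. For the injectivity, it suffices to check
that the image point determines $\theta$. This follows from Equation
\eqref{eq:theta} unless $\theta=\pm\frac\pi2$. In that case, we have
$y=y'=0$ and $|v|=1$. Hence $vv'=i$ if $\theta=\frac\pi2$, and $vv'=1$
if $\theta=-\frac\pi2$.
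\end{proof}

We fix an orientation of $\wh F$.

\begin{prop}\label{prop:geodesic}
The set $F=\Phi^{-1}(\wh F)$ is an $\RR$-surface in $X$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Phi} and Proposition \ref{prop:genus3}, the set $F$
is a closed embedded real-analytic surface. It finitely covers
$\wh F$, and we give it the induced orientation. Let $P$ be a
connected component of its preimage in $\hdc$. Since $P$ covers
$\wh F$, it contains a point $z$ such that $\varpi(z)\notin D$. As
$\sigma$ fixes $\varpi(z)$, it lifts to an anti-holomorphic
automorphism $\wt\sigma$ of $\hdc$ fixing $z$.

The map $\varpi$ is injective near $z$. Hence $\wt\sigma^2$ is the
identity near $z$, thus everywhere, and the fixed point set of
$\wt\sigma$ is an $\RR$-plane $P'$. For the same reason, $\wt\sigma$
fixes pointwise a neighbourhood of $z$ in $P$. By analyticity, we have
$P\subset P'$. Since $P$ is open and closed in $P'$, we have $P=P'$.
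\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:existence}]
Since $\Phi$ is transverse to $\wh F$, the Poincar\'e dual of $F$ is
the pullback by $\Phi$ of the Poincar\'e dual of $\wh F$. By the
K\"unneth formula, and as $Q$ has positive genus, the group
$H^2(Q\times Q;\ZZ)$ is generated by cup products of classes of degree
$1$. This proves the first claim.

Every homomorphism $\pi_1(X)\to\ZZ$ maps $\pi_1(X_d)$ into $d\ZZ$.
Hence the Poincar\'e dual of the preimage $F_d$ of $F$ is divisible by
$d$ in $H^2(X_d;\ZZ)$. It is the Chern class of a smooth complex line
bundle having a section $\tau$ which is transverse to the zero section
and has zero set $F_d$. This line bundle is therefore isomorphic to
$E^{\otimes d}$ for some complex line bundle $p:E\to X_d$. Then
$$
M_d=\{e\in E\;:\;e^{\otimes d}=\tau(p(e))\}
$$
is a $d$-fold cyclic cover of $X_d$ branched along $F_d$.
\end{proof}

\section{A cone metric with negative curvature operator}
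\label{sect:cone}

In this section, $F$ is any $\RR$-surface in any closed complex
hyperbolic surface $X$. By a {\it cone metric}, we mean a Riemannian
metric on $X-F$ which has the form \eqref{eq:warped} near $F$, where
\begin{itemize}
\item $t$ is a smooth odd function of $r$ with positive derivative,
\item $a_1$ and $a_2$ are smooth even functions with
$a_1(0)=a_2(0)=1$,
\item $a_3$ is a smooth odd function with $\kappa=a_3'(0)>0$.
\end{itemize}
Its {\it cone angle} is $2\pi\kappa$. The functions
$h_1,h_2,\mu_1,\mu_2$ are then smooth and vanish at $0$, while $h_3$
and $\mu_3$ have a simple pole. In Lemma \ref{lem:blocks}, the last
two only occur multiplied by one of the first four. Hence the blocks
$B_i$ extend smoothly to $t=0$, and they do so smoothly in families.

\begin{prop}\label{prop:cone}
There exists a cone metric with cone angle greater than $\pi$ whose
curvature operator is negative definite on $X-F$, and whose blocks
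$B_1(0)$, $B_2(0)$, $B_3(0)$ are negative definite.
\end{prop}

We look for it as a small perturbation of $g_0$. Given smooth even
functions $k,b$ with compact support in $]-r_0,r_0[$ and $b(0)=0$, let
$$
\beta_{k,b}=-2k(r)\,dr^2+2b(r)\cosh^2(2r)\,\alpha_1^2\;.
$$
Let $\V$ be the vector space spanned by these tensors and by the
smooth symmetric $2$-tensors with compact support in $X-F$. For every
$\beta\in\V$ and every small enough $\epsilon$, the tensor
$g_0+\epsilon\beta$ is a cone metric. Let
$$
L(\beta)=\Big(\frac{d}{d\epsilon}\Big|_{\epsilon=0}
\R_{g_0+\epsilon\beta}\Big)\Big|_{N\times N}\;.
$$

We denote by $I$ the scalar product on $N$, so that
$I(\xi_2,\xi_2)=I(\xi_3,\xi_3)=2$, and by $K$ the canonical bundle of
$X$. A real symmetric bilinear form $A$ on $N$ is determined by its
trace $\tr A$ and by the restriction $A^K\in K^{\otimes2}$ of its
complexification to $\Lambda^2T^{1,0}$. Near $F$, we write
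$A_{ij}=A(\xi_i,\xi_j)$.

\begin{lemm}\label{lem:linear}
In the first three assertions, all supports are compact in $X-F$.
\begin{enumerate}
\item[(1)] For every symmetric $2$-tensor $\beta$, we have
$\int_X\tr L(\beta)=0$.
\item[(2)] For every real function $\varphi$, we have
$L(\varphi\,g_0)=-\frac14(\Delta\varphi)\,I$, where
$\Delta=\tr\nabla^2$.
\item[(3)] For every section $q$ of $\operatorname{Sym}^2(T^{1,0})^*$,
in a unitary frame of $T^{1,0}$, we have
$$
L(q+\ov q)^K=-\tfrac12\big(\nabla_1\nabla_1q_{22}
-2\,\nabla_1\nabla_2q_{12}+\nabla_2\nabla_2q_{11}\big)\;.
$$
\item[(4)] With $h_1,h_2,h_3$ as in Equation \eqref{eq:model}, the
form $A=L(\beta_{k,b})$ satisfies $A_{23}=0$ and
\begin{align*}
A_{22}&=h_3\,b'+2h_1h_2\,b-h_2\,k'-2h_1h_3\,k\,,\\
A_{33}&=h_2\,b'+2h_1h_3\,b-h_3\,k'-2h_1h_2\,k\,.
\end{align*}
\end{enumerate}
In particular, $L(\beta)$ extends continuously to $X$ for every
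$\beta\in\V$.
\end{lemm}

\begin{proof}
By \cite[Thm.~1.174]{Bes}, the derivative of
$\R_{g_0+\epsilon\beta}(x\wedge y,z\wedge w)$ is
$$
\tfrac12\big(\nabla^2_{y,z}\beta(x,w)+\nabla^2_{x,w}\beta(y,z)
-\nabla^2_{x,z}\beta(y,w)-\nabla^2_{y,w}\beta(x,z)\big)
$$
plus terms which are linear in the curvature endomorphism of
$x\wedge y$. The latter terms vanish on $N$. Thus $\tr L(\beta)$ is
the contraction of $\nabla^2\beta$ with a parallel tensor. It is hence
a divergence, which proves (1).

Every $\xi\in N$ with $I(\xi,\xi)=2$ is equal to
$e_0\wedge e_3-e_1\wedge e_2$ in some orthonormal frame. The above
formula gives $L(\varphi\,g_0)(\xi,\xi)=-\frac12\Delta\varphi$, which
proves (2). It also gives (3), since $\nabla$ preserves types and
second covariant derivatives in directions of type $(1,0)$ commute.

Let us prove (4). Since $N$ is the kernel of $\R_{g_0}$, we may
compute $L$ using the frame $(e_0,\dots,e_3)$ of the perturbed metric.
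By Lemma \ref{lem:blocks}, we have $A_{23}=0$, and $A_{33}$ is the
first variation of
$$
W=-\frac{a_3''}{a_3}+\mu_3(\mu_1+\mu_2)-\mu_1\mu_2-h_1h_2-2m_3\;.
$$
To first order, the function $k$ replaces $\frac{d}{dr}$ by
$(1+\epsilon k)\frac d{dr}$ and does not change the $\mu_i$. Since
$m_3=-1$, its contribution is
$$
(-2k-h_3k')-2h_1h_2\,k+2k=-h_3k'-2h_1h_2\,k\;.
$$
The function $b$ replaces $a_1$ by $(1+\epsilon b)a_1$. The variations
of $h_1,\mu_1,\mu_2,\mu_3$ are then respectively
$$
b',\qquad -(\mu_1+\mu_2+\mu_3)\,b,\qquad \mu_3\,b,\qquad \mu_2\,b\;.
$$
By Equation \eqref{eq:model}, the corresponding partial derivatives of
$W$ are
$$
h_2,\qquad h_3-h_2,\qquad h_3-5\mu_1,\qquad \mu_1-h_2\;.
$$
The contribution of $b$ is therefore
$h_2b'+4\mu_1h_3\,b=h_2b'+2h_1h_3\,b$. The computation of $A_{22}$ is
the same, with the indices $2$ and $3$ exchanged.
\end{proof}

We denote by $\nabla''$ the part of type $(0,1)$ of the Levi-Civita
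connection. The next lemma is where the global geometry of $X$ enters.

\begin{lemm}\label{lem:nearly}
Let $s$ be a distributional section of $K^{\otimes2}$ over $X-F$ such
that $\nabla''\nabla''s=0$. Then $s$ extends to a real-analytic
section over $X$. If moreover $s(\zeta,\zeta)$ is equal to a constant
$\lambda$ on $F$, then $\lambda=0$.
\end{lemm}

\begin{proof}
We may assume that $P_0\subset\wt F$. We write the lift of $s$ to
$\hdc-\wt F$ as $f\,(dz_1\wedge dz_2)^{\otimes2}$. The metric, which
is parallel, identifies $\nabla''s$ with a section of the holomorphic
bundle $T^{1,0}\otimes K^{\otimes2}$. The assumption says that this
section is holomorphic. In other words, there are holomorphic
functions $f_1,f_2$ on $\hdc-\wt F$ such that
$\ov\partial f=\sum_if_i\,\ov\partial(\partial\psi/\partial z_i)$.
Hence, for a third holomorphic function $f_0$, we have
$$
f(z)=f_0(z)+\frac{f_1(z)\,\ov{z_1}+f_2(z)\,\ov{z_2}}{1-|z|^2}\;.
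$$

Holomorphic functions extend across $\RR$-planes. Indeed, by
homogeneity, it suffices to check this near $0\in P_0$. In the
coordinates $(z_1,w)$ defined by $z_2=i(z_1^2+w)$, we have
$P_0=\{z_1\in\RR,\ \Re w=-z_1^2\}$. In the bidisc
$\{|z_1|<\delta,\ |w|<\delta^2/4\}$, the complement of $P_0$ is
connected, and it contains the open sets $\{|z_1|>\delta/2\}$ and
$\{\Re w>0\}$. Hence Hartogs' theorem applies. Thus $f_0,f_1,f_2$
extend to $\hdc$, which proves the first claim.

For all $z,w\in\hdc$, let
$$
\wt s(z,w)=\Big(f_0(z)+\frac{f_1(z)\,\ov{w_1}+f_2(z)\,\ov{w_2}}
{1-z_1\ov{w_1}-z_2\ov{w_2}}\Big)(dz_1\wedge dz_2)^{\otimes2}\;.
$$
It is holomorphic in $z$, anti-holomorphic in $w$, and equal to $s(z)$
when $w=z$. Let $s_0$ be the positive multiple of the holomorphic
section $(1-z_1^2-z_2^2)^{-3}(dz_1\wedge dz_2)^{\otimes2}$ whose norm
is
\begin{equation}\label{eq:norm}
\|s_0(z)\|=\Big(\frac{1-|z|^2}{|1-z_1^2-z_2^2|}\Big)^3\;.
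\end{equation}
We have $s_0(\zeta,\zeta)=1$ on $P_0$. Let $\gamma\in\pi_1(X)$. The
holomorphic sections $z\mapsto\wt s(z,\gamma\sigma_0\gamma^{-1}z)$ and
$\lambda\,\gamma_*s_0$ agree on the $\RR$-plane
$\gamma P_0\subset\wt F$, hence everywhere. In particular,
\begin{equation}\label{eq:polar}
\|\wt s(0,\gamma\sigma_0\gamma^{-1}0)\|=
|\lambda|\;\|s_0(\gamma^{-1}0)\|\;.
\end{equation}

Assume that $\gamma$ is loxodromic, with attracting and repelling
fixed points $\gamma^+$ and $\gamma^-$ on the unit sphere, and that
$\gamma^-\notin\RR^2$. As $n\to+\infty$, the point
$\sigma_0\gamma^{-n}0$ tends to $\sigma_0\gamma^-\neq\gamma^-$, so
that $\gamma^n\sigma_0\gamma^{-n}0$ tends to $\gamma^+$. On the unit
sphere, the function $1-z_1^2-z_2^2$ only vanishes at the real points.
Hence $\|s_0(\gamma^{-n}0)\|$ tends to $0$ by Equation
\eqref{eq:norm}. Equation \eqref{eq:polar} applied to $\gamma^n$ gives
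in the limit
$$
f_0(0)+f_1(0)\,\ov{\gamma^+_1}+f_2(0)\,\ov{\gamma^+_2}=0\;.
$$
Since $\pi_1(X)$ is a lattice, the pairs $(\gamma^-,\gamma^+)$ are
dense in the square of the unit sphere. Thus this affine relation
holds on the whole sphere, and $f_0(0)=0$. Therefore $s(0)=0$, and
$\lambda=0$ since $0\in\wt F$.
\end{proof}

\begin{lemm}\label{lem:HB}
There exists $\beta\in\V$ such that $L(\beta)$ is negative definite at
every point of $X$.
\end{lemm}

\begin{proof}
Assume the contrary. In the Banach space of continuous fields of
symmetric bilinear forms on $N$ over $X$, the subspace $L(\V)$ is then
disjoint from the open convex cone of negative definite fields. By the
Hahn-Banach theorem, there is a nonzero continuous linear form $\nu$
which vanishes on $L(\V)$ and is nonnegative on the nonnegative
fields. By the Riesz theorem, $\nu$ is a vector-valued measure. We
write $\nu=\nu_F+\nu'$, where $\nu_F$ and $\nu'$ are its restrictions
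to $F$ and to $X-F$. Both are nonnegative on the nonnegative fields,
so that each of them is zero as soon as it vanishes on $I$. We prove
that $\nu_F=\nu'=0$, which is a contradiction.

Let $\phi:\RR\to[0,1]$ be a smooth even function, equal to $1$ near
$0$, with compact support in $]-1,1[$. Let
$\phi_\delta(r)=\phi(r/\delta)$.

\medskip\noindent{\bf Step 1.} We take $b=-k=r^2\phi_\delta$. By Lemma
\ref{lem:linear} (4), the fields $L(\beta_{k,b})$ are bounded
uniformly in $\delta$, are supported in $\{r\leq\delta\}$, and are
equal to $I$ on $F$. Letting $\delta$ tend to $0$, we obtain
$\nu_F(I)=0$. Hence $\nu_F=0$.

\medskip\noindent{\bf Step 2.} There are a nonnegative distribution
$\rho$ and a distributional section $s$ of $K^{\otimes2}$ on $X-F$
such that
\begin{equation}\label{eq:density}
\nu'(A)=\int\big(\rho\,\tr A+\Re\langle A^K,s\rangle\big)\;,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the Hermitian product. By Lemma
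\ref{lem:linear} (2), $\rho$ is harmonic, hence smooth. For every
Lipschitz function $\eta$ with compact support in $X-F$, integrating
$\Delta\rho=0$ against $\eta^2/(1+\rho)$ gives
$$
\int\eta^2\,|\nabla\log(1+\rho)|^2\leq4\int|\nabla\eta|^2\;.
$$
Take $\eta$ equal to $0$ for $r\leq\delta^2$, equal to $1$ outside
$\{r\leq\delta\}$, and affine in $\log r$ in between. Since $F$ has
codimension $2$, the right hand side is $O(1/|\log\delta|)$. As $X-F$
is connected, $\rho$ is constant.

We now apply $\nu$ to $L(q+\ov q)$, with $q$ as in Lemma
\ref{lem:linear} (3). The term containing $\rho$ vanishes by Lemma
\ref{lem:linear} (1). Using both $q$ and $iq$, we obtain
$$
\int\big\langle\nabla_1\nabla_1q_{22}-2\,\nabla_1\nabla_2q_{12}
+\nabla_2\nabla_2q_{11}\,,\;s\big\rangle=0\;.
$$
Since $q$ is arbitrary and $\nabla''\nabla''s$ is symmetric,
integration by parts gives $\nabla''\nabla''s=0$. By Lemma
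\ref{lem:nearly}, $s$ extends continuously to $X$. Thus $\nu=\nu'$ has
a continuous density on $X$. Near $F$, we write the integrand of
Equation \eqref{eq:density} as
$$
n_{22}A_{22}+2\,n_{23}A_{23}+n_{33}A_{33}\,,
$$
where the symmetric matrix $(n_{ij})$ is continuous and positive
semidefinite.

\medskip\noindent{\bf Step 3.} We take $b=0$ and $k=\phi_\delta$. By
Lemma \ref{lem:linear} (4), for $A=L(\beta_{k,0})$, the functions
$A_{22}$ and $A_{33}+k'\coth r$ are bounded uniformly in $\delta$, and
are supported in $\{r\leq\delta\}$. The volume form is
$\frac14\sinh(4r)\,dr\wedge\alpha_1\wedge\alpha_2\wedge\alpha_3$, and
the measures $-\frac14k'(r)\coth(r)\sinh(4r)\,dr$ on $[0,r_0[$
converge weakly to the unit Dirac mass at $0$. Letting $\delta$ tend
to $0$ in the equality $\nu(A)=0$, we obtain $\int_Fn_{33}=0$. By
positivity, we have $n_{33}=n_{23}=0$ on $F$.

On $F$, Equation \eqref{eq:zeta} gives
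$$
\tr A=\tfrac12(A_{22}+A_{33})\quad{\rm and}\quad
A^K(\zeta,\zeta)=\tfrac14(A_{33}-A_{22}+2iA_{23})\;.
$$
Hence the equalities $n_{33}=n_{23}=0$ mean that
$s(\zeta,\zeta)=-2\rho$ on $F$. By Lemma \ref{lem:nearly}, we have
$\rho=0$. Thus $\nu'(I)=0$, and $\nu'=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
We use the following elementary fact. Let $(A_\epsilon)$ be a smooth
family of symmetric bilinear forms on a vector bundle over a compact
space. If $A_0$ is nonpositive with constant rank, and if the
derivative at $\epsilon=0$ is negative definite on the kernel of
$A_0$, then $A_\epsilon$ is negative definite for all small
$\epsilon>0$.

Let $\beta$ be given by Lemma \ref{lem:HB}. There is $r_1>0$ such that
$\beta$ has the form $\beta_{k,b}$ on $\{r\leq r_1\}$. We apply this
fact to $\R_{g_0+\epsilon\beta}$ over $X-\{r<r_1\}$, and to the blocks
$B_i$, seen as functions of $r$, over $[0,r_1]$. Since the cone angle
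of $g_0+\epsilon\beta$ tends to $2\pi$ as $\epsilon\to0$, the result
follows.
\end{proof}

\section{Smooth metrics, signatures and K\"ahler groups}
\label{sect:smooth}

In this section, we first modify the cone metric near $F$ so that it
lifts to a smooth metric on the branched cover. The second step of the
proof adapts the convexity argument of Gromov-Thurston \cite{GT}.

\begin{proof}[Proof of Theorem \ref{theo:curvature}]
We start with the cone metric of Proposition \ref{prop:cone}, for
which $\kappa>\frac12\geq\frac1d$. Let $p_1=a_1''(0)$, $p_2=a_2''(0)$
and $\ell=a_3'''(0)/\kappa$. As $t\to0$, the functions
$h_1/t$, $h_2/t$, $th_3$, $\mu_1/t$, $\mu_2/t$, $t\mu_3$ tend
respectively to
\begin{equation}\label{eq:limits}
p_1,\quad p_2,\quad 1,\quad\frac{\kappa^2+p_1-p_2}{2\kappa},\quad
\frac{\kappa^2+p_2-p_1}{2\kappa},\quad-\frac1\kappa\;.
\end{equation}
By Lemma \ref{lem:blocks}, we have $B_1(0)=C(p_1,p_2)$ and
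$B_2(0)=C(p_2,p_1)$, where
$$
C(x,y)=\begin{pmatrix}-x&\frac{\kappa^2+x-y}{2\kappa}\\[3pt]
\frac{\kappa^2+x-y}{2\kappa}&-y-\frac{x-y}{\kappa^2}\end{pmatrix},
\quad{\rm and}\quad
B_3(0)=\begin{pmatrix}-\ell&-\kappa\\-\kappa&-1\end{pmatrix}.
$$
These three blocks are negative definite. Since $C$ is affine, so is
$C(p_0,p_0)$, where $p_0=\frac12(p_1+p_2)$. Hence
\begin{equation}\label{eq:slack}
p_0>\frac\kappa2\qquad{\rm and}\qquad\ell>\kappa^2\;.
\end{equation}

\medskip\noindent{\bf Step 1.} We make $a_1$ and $a_2$ equal near $0$.
Given a small $\delta>0$, let $\eta:[0,\delta]\to[0,\frac12]$ be a
smooth function, equal to $\frac12$ near $0$ and to $0$ near $\delta$,
with $|t\eta'|\leq\delta$ and $|t^2\eta''|\leq\delta$. A slowly
varying function of $\log t$ has these properties. We replace $a_1$
and $a_2$ on $[0,\delta]$ by
$$
\wt a_1=(1-\eta)a_1+\eta\,a_2\qquad{\rm and}\qquad
\wt a_2=\eta\,a_1+(1-\eta)a_2\;.
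$$
Let $\wt p_1=(1-\eta)p_1+\eta p_2$ and
$\wt p_2=\eta p_1+(1-\eta)p_2$. Since $a_1-a_2$ vanishes to order $2$
at $0$, we have on $[0,\delta]$
$$
\wt a_i=1+\big(\tfrac12\wt p_i+O(\delta)\big)t^2,\qquad
\wt a_i{}'=\big(\wt p_i+O(\delta)\big)t,\qquad
\wt a_i{}''=\wt p_i+O(\delta)\;.
$$
Hence the six functions above are given, up to $O(\delta)$, by the
expressions \eqref{eq:limits} with $\wt p_i$ in place of $p_i$. Up to
$O(\delta)$, the new blocks are therefore
$$
(1-\eta)B_1(0)+\eta B_2(0),\qquad
\eta B_1(0)+(1-\eta)B_2(0),\qquad B_3(0)\;.
$$
They are negative definite if $\delta$ is small enough. We may thus
assume that $a_1$ and $a_2$ are equal near $0$ to the same smooth even
function $a$, with $a(0)=1$ and $a''(0)=p_0$.

\medskip\noindent{\bf Step 2.} We lower the cone angle to $2\pi/d$.
Fix $\ell_1,\ell_2$ with $\kappa^2<\ell_2<\ell_1<\ell$, and let
$$
c_1(t)=\frac{\sinh(\sqrt\ell\;t)}{d\,\sqrt\ell}\;.
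$$
We now take a new $\delta>0$, so small that $a_1=a_2=a$, $a_3>c_1$ and
$a_3''>\ell_1a_3$ on $]0,\delta]$. We claim that there is a smooth
function $c$ on $[0,\delta]$, equal to $c_1$ near $0$ and to $a_3$
near $\delta$, such that $c''\geq\ell_2\,c>0$ on $]0,\delta]$.

With $\phi_\delta$ as in the proof of Lemma \ref{lem:HB}, fix $\tau>0$
small enough for $c_2=a_3-\tau\phi_\delta$ to satisfy
$c_2''\geq\ell_1c_2$ on $[0,\delta]$. We have $c_2(0)<c_1(0)$, and
$c_2=a_3>c_1$ near $\delta$. Given $\epsilon\in\,]0,\frac\tau2[$, let
$m$ be a smooth convex function with $m(x)=|x|$ for $|x|\geq\epsilon$,
and let
$$
c=\tfrac12\big(c_1+c_2+m(c_1-c_2)\big)\geq\max(c_1,c_2)\;.
$$
At each point, $c''$ is at least a convex combination of $c_1''$ and
$c_2''$. Where $|c_1-c_2|>\epsilon$, we have $c=\max(c_1,c_2)$ and
$c''\geq\ell_1c$. At the other points, we have
$c''\geq\ell_1\min(c_1,c_2)\geq\ell_1(c-\epsilon)$. These points stay
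away from $0$ uniformly in $\epsilon$, so that $c\geq c_1$ is bounded
from below there by a positive constant independent of $\epsilon$.
The claim follows by taking $\epsilon$ small enough.

We replace $a_3$ by $c$ on $[0,\delta]$. By convexity, we have
$$
\frac1d\leq\frac ct\leq c'\leq a_3'(\delta)=\kappa+O(\delta)\;.
$$
We now have $\mu_1=\mu_2=\frac{c}{2a^2}$ and
$\mu_3=-\frac1c-\frac{c}{2a^2}$. Hence Lemma \ref{lem:blocks} gives,
on $]0,\delta]$,
$$
B_1=B_2=\begin{pmatrix}-p_0&c'/2\\c'/2&-p_0\,tc'/c\end{pmatrix}
+O(\delta),\qquad
B_3=\begin{pmatrix}-c''/c&-c'\\-c'&-1\end{pmatrix}+O(\delta)\,,
$$
with constants independent of the choice of $c$. We have $tc'/c\geq1$
and $c''/c\geq\ell_2>\kappa^2$. By Equation \eqref{eq:slack}, these
matrices are negative definite if $\delta$ is small enough.

\medskip\noindent{\bf Step 3.} We have obtained a metric on $X-F$ with
negative definite curvature operator, uniformly so near $F$. Let
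$p:M\to X$ be a $d$-fold cyclic cover branched along $F$. The preimage
of a tubular neighbourhood of $F$ is a disc bundle over $F$, whose
circle bundle is a fibrewise $d$-fold cover of $T^1F$. The form
$\wt\alpha=\frac1d\,p^*\alpha_3$ is a connection form on this circle
bundle, with period $2\pi$ on the fibres. Near the zero section, the
lifted metric is
$$
dt^2+\frac{\sinh^2(\sqrt\ell\;t)}{\ell}\;\wt\alpha^2+a(t)^2\,g_F\;,
$$
where $g_F=\alpha_1^2+\alpha_2^2$ is the hyperbolic metric of $F$.
Since $a$ is even, this metric extends smoothly across the zero
section, with $t$ as radial coordinate. Its curvature operator is
negative definite there by continuity.
\end{proof}

We now turn to the topology of these manifolds. We use two results on
a harmonic map $f$ defined on a compact K\"ahler manifold. Such a map
exists in every homotopy class when the target is closed and
negatively curved \cite{ES}.
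\begin{enumerate}
\item[(a)] If the target has negative definite curvature operator,
then $f$ has rank at most $2$ everywhere \cite{Sam}.
\item[(b)] If the target is a closed complex hyperbolic surface, then
either $f$ is surjective and holomorphic or anti-holomorphic, or $f$
factors through a point, a circle or a compact Riemann surface, see
\cite{Siu} and \cite[\S 7]{CT}.
\end{enumerate}

\begin{coro}\label{coro:kahler}
Let $M$ be a finite cover of a branched cover as in Theorem
\ref{theo:curvature}. Every continuous map from a compact K\"ahler
manifold to $M$ induces the zero map on $H^4(M;\RR)$, and $\pi_1(M)$
is not a K\"ahler group.
\end{coro}

\begin{proof}
The first claim follows from Theorem \ref{theo:curvature} and Property
(a). Assume that $\pi_1(M)$ is isomorphic to $\pi_1(Z)$, where
$(Z,\omega_Z)$ is a compact K\"ahler manifold of dimension $n$. Since
$M$ is aspherical, this isomorphism is induced by a map $c:Z\to M$.
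Let $p:M\to X$ be the projection, which has nonzero degree, and let
$f$ be a harmonic map homotopic to $p\circ c$.

If $f$ is surjective and holomorphic or anti-holomorphic, then
$\int_Zf^*\omega_X^2\wedge\omega_Z^{n-2}>0$, where $\omega_X$ is the
K\"ahler form of $X$. This contradicts the first claim. Hence, by
Property (b), the morphism $p_*:\pi_1(M)\to\pi_1(X)$ factors through a
group of cohomological dimension at most $2$. Since $X$ is aspherical,
$p^*$ vanishes on $H^4(X;\RR)$, which contradicts $\deg p\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:intro}]
We return to the notation of Section \ref{sect:surface}. We have
$\chi(S-D)=2$. Each of the ten curves of $D$ is a sphere containing
three double points of $D$. Among the fifteen double points, three
have weights $(4,4)$ and twelve have weights $(4,8)$. Hence the
orbifold Euler characteristic of $S$ is
$$
2-\frac64-\frac48+\frac3{16}+\frac{12}{32}=\frac9{16}\;.
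$$
Let $n$ be the degree of the map $X_d\to Q\times Q$. The orbifold
cover $X_d\to S$ has degree $256\,n$, and the cover $F_d\to\wh F$ has
degree $n$. Since $\chi=3\sign$ for closed complex hyperbolic
surfaces, and by Equation \eqref{eq:selfint}, we have
$$
\chi(X_d)=144\,n,\qquad\sign(X_d)=48\,n,\qquad
F_d\cdot F_d=-\chi(F_d)=4\,n\;.
$$
The Riemann-Hurwitz formula and Hirzebruch's formula for the signature
of a cyclic branched cover \cite{Hi1} give
\begin{align*}
\chi(M_d)&=d\,\chi(X_d)-(d-1)\,\chi(F_d)=4n\,(37\,d-1)\,,\\
\sign(M_d)&=d\,\sign(X_d)-\frac{d^2-1}{3d}\;F_d\cdot F_d
=\frac{4n\,(35\,d^2+1)}{3d}\;.
\end{align*}
This proves the first claim.

Two closed oriented aspherical $4$-manifolds with commensurable
fundamental groups have homotopy equivalent finite covers. Hence they
have the same ratio $|\sign|/\chi$ whenever it is defined. For $M_d$,
this ratio is $\frac{35+d^{-2}}{3(37-d^{-1})}$, which is positive and
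strictly decreasing in $d$. It vanishes for real hyperbolic
$4$-manifolds. By Hirzebruch's formula, it also vanishes for
Gromov-Thurston $4$-manifolds, whose branch loci are null-homologous.
Finally, the finite index subgroups of a K\"ahler group are K\"ahler
groups, so that the remaining claim follows from Corollary
\ref{coro:kahler}.
\end{proof}

\end{document}
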